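# PULLBACKS SHRINK AT EVERY NON-RECURRENT POINT OF A JULIA SET

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for an arbitrary rational map, every non-recurrent point of the Julia set has a neighborhood whose pullbacks shrink uniformly to points. No condition is put on the critical orbits, so this extends Mañé's theorem into the limit sets of recurrent critical points. More precisely, shrinking can fail only at points whose orbits are almost periodic on every large time scale, and the set where it fails is nowhere dense in the Julia set. As an application, suppose that there are no parabolic cycles and that each critical orbit in the Julia set is dense there, or merely has a non-recurrent point in its closure. Then the Julia set is locally connected whenever it is connected. No puzzles are used.

## 1. Introduction

Most of what is known about the topology of Julia sets rests on one fact: small disks stay small when they are pulled back. The description of disconnected Julia sets by Pilgrim and Tan [PT] and the classification of Cantor circles by Qiu, Yang and Yin [QYY] concern geometrically finite maps, where pullbacks are easy to control. In this paper we study pullbacks for all rational maps.

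Let $f$ be a rational map of degree $d\ge2$ with Julia set $J$. We call $x\in J$ a *shrinking point* if there is a disk $B$ around $x$ such that the largest diameter of a component of $f^{-n}(B)$ tends to $0$ as $n\to\infty$. Let $Z(f)$ be the set of all other points of $J$. It is compact and forward invariant.

Mañé [Ma] proved that $x$ is a shrinking point if it is not parabolic and does not lie in the limit set of a recurrent critical point. This gives no information once a critical orbit is dense in $J$. Recurrence has been treated mainly in two ways. The first is to assume derivative growth or backward contraction along the critical orbits [PRS, RL]. The second is to use puzzles, as for polynomials [Hu, KS, QY], McMullen maps [QWY], Newton maps [WYZ] and exposed Julia components [Ze]. A general rational map has no known puzzle.

This leaves three questions. (1) At which points can shrinking fail? (2) Can it fail on the whole Julia set? (3) Is there a criterion for local connectivity which allows dense critical orbits and needs neither a puzzle nor a growth condition?

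**Theorem 1.1.** *Let $f$ be a rational map of degree at least two. Every non-recurrent point of $J$ is a shrinking point.*

The proof gives more. We call $x$ *repetitive* if for every $\eta>0$ and every sufficiently large $N$ there is an integer $1\le q\le\eta N$ such that
$$\operatorname{dist}(f^t(x),f^{t+q}(x))\le\eta\qquad(0\le t\le N).$$
This is a version, at all large scales, of the repetition property in [BD]. Repetitive points are recurrent, so Theorem 1.1 follows from the next result.

**Theorem 1.2.** *Every point of $Z(f)$ is repetitive.*

The set $Z(f)$ contains all indifferent cycles in $J$ and the boundaries of all rotation domains. Since strictly preperiodic points are dense in $J$, we obtain a negative answer to (2).

**Corollary 1.3.** *The set $Z(f)$ is nowhere dense in $J$. The boundary of a Siegel disk or Herman ring consists of repetitive points, and is never the whole Julia set.*

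The last assertion is Makienko's conjecture for Fatou components on which the return map has degree one (see [CMMR, Er]). For neutral quadratic polynomials, much finer information comes from the bounds of Dudko and Lyubich [DL]. The next theorem answers (3).

**Theorem 1.4.** *Suppose that $f$ has no parabolic cycle, and that the closure of the orbit of each critical point in $J$ contains a point which is not repetitive. Then $Z(f)=\emptyset$. If $J$ is connected, it is locally connected.*

A critical point $c\in J$ satisfies the hypothesis if its orbit is dense in $J$, or if its orbit closure contains a repelling cycle (Remark 5.2). No rate of recurrence is required. Some exception is necessary, since Cremer polynomials have Julia sets which are not locally connected. We do not decide local connectivity in the remaining case, where a critical orbit closure consists of repetitive points.

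The analytic input is Lemma 2.2. It uses the Gauss–Bonnet area count from Ye's proof of Sullivan's theorem [Ye], developed further in [PRW, Li]; see also the finite type estimates of Geyer [Ge]. Its square root gain plays the role of the quasi-additivity law of Kahn and Lyubich [KL]. The covering inductions in §§4–5 follow Mañé (see [ST]), and Lemma 3.3 is a metric form of the periodicity argument of Fine and Wilf [FW]. The main new point is Lemma 3.1, which prevents errors from accumulating over infinitely many scales.

In §2 we introduce a sequence of distances adapted to $f$. In §3 we study points with no short approximate period. Theorem 1.2 is proved in §4 and Theorem 1.4 in §5. The proof of Lemma 2.2 is postponed to §6.

*Notation.* Unmarked distances and diameters are spherical, and $B(x,r)$ is a spherical disk. For a hyperbolic domain $U$, the metric of curvature $-1$ is $\rho_U$, with distance $\operatorname{dist}_U$ and open disks $D_U(x,R)$. We write $z_t=f^t(z)$. A *pullback* of a connected set $E_0$ is a sequence $E_0,\dots,E_n$ in which $E_s$ is a component of $f^{-1}(E_{s-1})$. A finite sequence of sets has *multiplicity at most $k$* if no point lies in more than $k$ of its terms. All constants may depend on $f$.

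## 2. Distances adapted to the iterates

Fix a small $\delta\in(0,\operatorname{diam}J)$ such that $f(B(z,\delta))\subset B(f(z),1)$ for all $z$, and such that distinct critical values are more than $\delta$ apart. We use two standard facts.

**(F1)** Let $c>0$. Every disk of radius $c$ centered on $J$ has an iterate, of order bounded in terms of $c$, with diameter greater than $\delta$. All its iterates have diameter bounded below in terms of $c$.

**(F2)** Let $g:U'\to U$ be a proper map of degree at most $D$ between simply connected hyperbolic domains. Then each component of $g^{-1}(D_U(y,R))$ is simply connected and has $U'$-diameter at most $2D(R+\log 2D)$. Indeed, $g$ is a Blaschke product in suitable coordinates, and each point of the preimage is within $R+\log 2D$ of a preimage of $y$.

An *$n$-disk* is a holomorphic map $\varphi:\mathbb D\to\overline{\mathbb C}$ with $\operatorname{diam}f^t(\varphi(\mathbb D))\le\delta$ for $0\le t\le n$. Let $\sigma_n$ be the conformal metric with spherical density
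$$\sigma_n(z)=\inf\{2/\|\varphi'(0)\|:\ \varphi\text{ is an $n$-disk},\ \varphi(0)=z\}.$$
This density is upper semicontinuous and lies between two positive constants depending on $n$. Let $d_n$ be the path distance of $\sigma_n$, with open balls $B_n(z,R)$.

The following properties are immediate from the definition.

- The metrics $\sigma_n$ increase with $n$.
- An $n$-disk does not increase lengths from $\rho_{\mathbb D}$ to $\sigma_n$.
- For $t\le n$, the map $f^t$ does not increase lengths from $\sigma_n$ to $\sigma_{n-t}$.

By Montel's theorem there is a constant $C_0$ such that
$$\sigma_n\le C_0\,\rho_U\quad\text{for all $n$ and every domain $U$ in the Fatou set.}\tag{2.1}$$

Let $G_n(x)$ be the component containing $x$ of
$$\{z:\operatorname{dist}(z_t,x_t)<\delta/2\ \text{ for }0\le t\le n\}.$$
It is simply connected by the maximum principle, and $f^t(G_n(x))\subset G_{n-t}(x_t)$. Its Riemann map is an $n$-disk, so
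$$D_n(x,R):=D_{G_n(x)}(x,R)\subset B_n(x,R).$$
The disks $D_n(x,R)$ decrease with $n$. By the Schwarz lemma,
$$\varphi(\tfrac14\mathbb D)\subset G_n(\varphi(0))\quad\text{for every $n$-disk }\varphi.\tag{2.2}$$

**Lemma 2.1.** *Let $R>0$.*

*(1) We have $\sup_{x\in J}\operatorname{diam}B_n(x,R)\to0$ as $n\to\infty$.*

*(2) Choose $m$ such that $\operatorname{diam}B_m(x,R+1)<\delta/8$ for all $x\in J$. If $x\in J$ and $n\ge m$, then $B_n(x,R)\subset G_{n-m}(x)$, and $\rho_{G_{n-m}(x)}\le3\sigma_n$ on this ball.*

*Proof.* By (2.2) and Koebe's theorem, $G_n(z)$ contains $B(z,c/\sigma_n(z))$ for some fixed $c>0$. By (F1) there are $\eta_n\to0$ such that no $G_n(z)$ contains a disk of radius $\eta_n$ centered on $J$. Hence
$$\sigma_n(z)\ge \frac{c}{\operatorname{dist}(z,J)+\eta_n}.$$
Integration along paths starting on $J$ gives (1).

For $t\le n-m$, the map $f^t$ sends the connected set $B_n(x,R+1)$ into $B_m(x_t,R+1)$. So $B_n(x,R+1)\subset G_{n-m}(x)$. An $n$-disk centered in $B_n(x,R)$ maps $\{|\zeta|<\tanh\frac12\}$ into $B_n(x,R+1)$. Since $\tanh\frac12>\frac13$, (2) follows. $\square$

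**Lemma 2.2.** *For each $k$ there is a constant $C_k$ with the following property. Let $V_0,\dots,V_{2n}$ be simply connected domains of diameter at most $\delta/8$ and multiplicity at most $k$, with $f(V_t)\subset V_{t+1}$. Then for all $a,b\in V_0$ we have $V_0\subset G_n(a)$ and*
$$d_n(a,b)\le\operatorname{dist}_{G_n(a)}(a,b)\le C_k\sqrt{1+\operatorname{dist}_{V_0}(a,b)}.$$

This is proved in §6. We also need a version for pullbacks.

**Lemma 2.3.** *For each $k$ there is a constant $C_k'$ such that the following holds for every $R>0$ and all $m\ge m(k,R)$. Let $y\in J$ and $0<\varrho\le R$, and let $V_0,\dots,V_n$ be a pullback of $D_m(y,2\varrho)$ of multiplicity at most $k$. If $E\subset V_n$ is a component of $f^{-n}(D_m(y,\varrho))$, then*
$$E\subset D_{\lfloor n/2\rfloor}\big(z,\,C_k'\sqrt{1+\varrho}\big)\quad\text{for every }z\in E.$$

*Proof.* At most $I=(2d-2)k$ of the $V_s$ contain a critical value. Put
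$$U^i=D_m\Big(y,\Big(2-\frac{i}{2I+2}\Big)\varrho\Big),\qquad 0\le i\le 2I+2.$$
Let $U^i_s$ be the component of $f^{-s}(U^i)$ containing $f^{n-s}(E)$. The set $U^{i+1}$ is a hyperbolic disk in $U^i$ of radius at most $C(1+\varrho)$, where $C$ depends only on $k$. Let $i(s)\le I$ be the number of $t<s$ for which $V_t$ contains a critical value.

We claim that $U_s^{i(s)}$ is simply connected and that $f^s$ has degree at most $d^{i(s)}$ on it. Suppose this holds for some $s$, and write $i=i(s)$.

By (F2), $U_s^{i+1}$ is simply connected and has diameter at most $C(1+\varrho)$ in $U_s^i$. It also meets $J$. Suppose its spherical diameter exceeds $\delta/8$. By Koebe's theorem, $U_s^i$ then contains a disk centered on $J$ of radius at least $c(k,R)>0$. The constant is uniform because $U_s^i$ omits one of two fixed cycles of length at least three. For large $m$ this contradicts (F1) and Lemma 2.1(1).

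Thus $\operatorname{diam}U_s^{i+1}\le\delta/8$, and this domain contains at most one critical value. Its preimage components are therefore simply connected. This proves the claim for $s+1$ if $V_s$ contains a critical value. Otherwise the next pullback of $U^i_s$ is univalent, and the claim follows again.

So all the $U_s^{I+1}$ are simply connected and have diameter at most $\delta/8$. By (F2), $E$ has diameter at most $C(1+\varrho)$ in $U_n^{I+1}$. Apply Lemma 2.2 to $U_n^{I+1},U_{n-1}^{I+1},\dots$ $\square$

## 3. Points without short approximate periods

Fix an integer $K\ge10^8$ and put
$$\Lambda=4000,\quad S=\Lambda K,\quad\varepsilon=10^{-4}/S,\quad H=20S+1,\quad k=150KH,\quad k_1=k+8\Lambda K.$$
Choose $M\ge1$ with $C'_{k_1}\sqrt{1+M}\le M$.

The number $L$ will be large in terms of these constants. Given $L$, let $n_1$ be the integer $m$ of Lemma 2.1(2) for $R=7SL$. Finally, $N_0$ will be large in terms of $L$ and $n_1$.

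Throughout, $N\ge N_0$ is an integer and $P=N/K$. Define
$$A_N(z)=\min_{1\le q\le N/K}d_N(z,z_q).$$
Then
$$|A_N(z)-A_N(w)|\le2d_{2N}(z,w).\tag{3.1}$$

A time $t$ is *clear* for $z$ if $A_N(z_t)\ge L/2$. Times $t_1<t_2<\cdots$ are *separated* if $t_1\ge6N$ and $t_{i+1}-t_i\ge6N$ for all $i$.

The first lemma says that an orbit with many clear times expands the paths issuing from it.

**Lemma 3.1.** *Let $1\le b\le2S$ be an integer. Let $\gamma$ be a path starting at $z\in J$ with $\sigma_{N'}$-length at most $bL$. Suppose that $z$ has $10b+1$ separated clear times, none exceeding $N'-2N$. Then $\gamma\subset B_{2N}(z,\varepsilon L)$.*

*Proof.* Fix $\ell\ge1$ with $C_{4K+1}\sqrt{1+6\ell}<\varepsilon\ell/(4S)$. We may assume $L\ge120\ell$.

We first prove the following claim. Let $\gamma'$ be an initial subpath of $\gamma$, let $t\ge0$, and let $t'$ be a clear time with $t+6N\le t'\le N'-2N$. If $f^t(\gamma')$ reaches $d_{2N}$-distance $\varepsilon L$ from $z_t$, then $f^{t'}(\gamma')$ reaches $d_{2N}$-distance $L/5$ from $z_{t'}$.

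Cut $f^t(\gamma')$ into at most $4SL/\ell$ pieces of $\sigma_{N'-t}$-length at most $\ell$. One of them has endpoints $a,a'$ with
$$d_{2N}(a,a')\ge\varepsilon\ell/(4S).$$
Put $m=N'-t-n_1$. By Lemma 2.1(2), $f^t(\gamma')$ lies in $G_m(z_t)$, and the distance from $a$ to $a'$ in this domain is at most $3\ell$.

For $0\le j\le4N$, let $V_j$ be the hyperbolic disk of radius $6\ell$ about $a_j$ in $G_{m-j}(z_{t+j})$. Then $f(V_j)\subset V_{j+1}$ and $\operatorname{dist}_{V_0}(a,a')\le6\ell$. Also $V_j\subset B_{n_1}(z_{t+j},7SL)$, so $\operatorname{diam}V_j\le\delta/8$.

By Lemma 2.2 and the choice of $\ell$, these disks have multiplicity greater than $4K+1$. Hence $V_j\cap V_{j+q}\ne\emptyset$ for some $j$ and some $1\le q\le P$. This gives
$$d_{m-j-q}(a_j,a_{j+q})\le12\ell.$$
Push this inequality forward to $y=f^{t'-t}(a)$. Since $N'-t'-n_1-q\ge N$, we get $A_N(y)\le12\ell\le L/10$. As $t'$ is clear, (3.1) gives $d_{2N}(y,z_{t'})\ge L/5$. The claim is proved.

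Suppose now that the lemma fails. Let $t_0=0$, and let $t_1,\dots,t_{10b+1}$ be the given times. Let $\gamma_i$ be the shortest initial subpath of $\gamma$ whose image under $f^{t_i}$ reaches $d_{2N}$-distance $\varepsilon L$ from $z_{t_i}$.

By the claim and induction, $\gamma_i$ exists and is an initial subpath of $\gamma_{i-1}$. The image under $f^{t_i}$ of the remaining part of $\gamma_{i-1}$ has $\sigma_{2N}$-length at least $L/5-\varepsilon L\ge L/10$. So this remaining part has $\sigma_{N'}$-length at least $L/10$. Summing over $i$, we find that $\gamma$ is longer than $bL$, a contradiction. $\square$

**Lemma 3.2.** *Let $z\in J$ satisfy $A_N(z)\ge3L/4$, and suppose that $z$ has $H$ separated clear times not exceeding an integer $T$. Then one of the following holds.*

*(i) $A_{N'}(z)\ge2L$ for some $N'$ with $2N\le N'\le2T$.*

*(ii) There are an integer $q$ with $P<q\le3\Lambda P$ and a path $\gamma$ from $z$ to $z_q$ such that $f^t(\gamma)\subset B_{2N}(z_t,\varepsilon L)$ for $0\le t\le800N$.*

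*Proof.* Assume that (i) fails. For each integer $N'\in[2N,2T]$ there are then $q\le N'/K$ and a path $\gamma$ from $z$ to $z_q$ of $\sigma_{N'}$-length less than $2L$. Note that $2T\ge12HN\ge3\Lambda N$.

Call $N'\in[\Lambda N,2T]$ *rich* if $[N'/4,N'/2]$ contains $21$ separated clear times. We claim that if $N'=2T$ or $N'$ is rich, then
$$d_{2N}(z,z_{jq})\le S\varepsilon L\quad\text{whenever }j\le S\text{ and }jq\le N'/5.\tag{3.2}$$

If $N'=2T$, the concatenation of $\gamma,f^q(\gamma),\dots,f^{(j-1)q}(\gamma)$ has $\sigma_{\lfloor3N'/4\rfloor}$-length at most $2SL$. So Lemma 3.1 applies with $b=2S$.

If $N'$ is rich, Lemma 3.1 applies with $b=2$ to $f^t(\gamma)$ for each $t\le N'/5$. It gives
$$f^t(\gamma)\subset B_{2N}(z_t,\varepsilon L)\qquad(0\le t\le N'/5),\tag{3.3}$$
and (3.2) follows.

Since $S\varepsilon=10^{-4}$, the times $jq$ in (3.2) are clear by (3.1). Moreover $q>P$, because $A_N(z)\ge3L/4$.

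Suppose that $N'\ge3\Lambda N$, and put $N''=\max\{\Lambda N,200q\}$. Then $N''/2\le\min\{N'/5,\,Sq\}$, so every multiple of $q$ in $[N''/4,N''/2]$ is clear. This interval has length at least $22(q+6N)$. Hence $N''$ is rich, and $N''<N'$.

Starting from $N'=2T$ and repeating, we reach a rich $N'<3\Lambda N$. For this $N'$ we have $q\le3\Lambda P$, and (3.3) gives (ii). $\square$

In case (ii) the orbit follows a short approximate cycle. We next show that a backward orbit cannot drift slowly away from this cycle.

**Lemma 3.3.** *Let $z$ and $q$ be as in Lemma 3.2(ii), and let $(z_{-s})$ be a backward orbit of $z$. If $A_{\Lambda N}(z_{-iq})<2L$ for $1\le i\le j$, then $d_{2N}(z_{-jq},z)\le\varepsilon L$.*

*Proof.* Put $U=D_{2N-n_1}(z,L/100)$. By Lemma 2.1(2), $U\supset B_{2N}(z,L/300)$. By (ii), the paths $f^{iq}(\gamma)$ with $iq\le400N$ lie in $B_{2N}(z,S\varepsilon L)\subset U$.

Choose a multiple $m$ of $q$ in $[4N,5N]$. Let $W$ be the component of $f^{-m}(U)$ containing $z$. By the preceding paragraph, $z_{iq}\in W$ for $0\le iq\le300N$.

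Consider a pullback of $D_{2N-n_1}(z,L/50)$. If two terms whose indices differ by at most $P$ had a common point, we would get $A_N(z)\le L/25$. So a pullback of length $m$ has multiplicity at most $5K+1$. For large $L$, Lemma 2.3 gives
$$W\subset B_{2N}(z,\varepsilon L).\tag{3.4}$$

We show by induction that $z_{-jq}\in W$. Let $y=z_{-jq}$ with $j\ge1$. By the induction hypothesis, $y_{iq}\in W$ for $q\le iq\le300N$. In particular, these times are clear for $y$.

Since $A_{\Lambda N}(y)<2L$, there are $1\le p\le\Lambda P$ and a path $\beta$ from $y$ to $y_p$ of $\sigma_{\Lambda N}$-length less than $2L$. Lemma 3.1 with $b=2$ gives
$$f^t(\beta)\subset B_{2N}(y_t,\varepsilon L)\qquad(0\le t\le10N).\tag{3.5}$$

For $0\le i\le3\Lambda$ we have $ip\le3\Lambda^2P\le N$. Choose a positive multiple $u_i$ of $q$ such that
$$\tau_i=u_i+ip\in[2N,2N+q).$$
By (3.4) and (3.5), every $y_{\tau_i}$ lies within $d_{2N}$-distance $(3\Lambda+1)\varepsilon L$ of $z$.

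Since $q\le3\Lambda P$, two of the numbers $\tau_i$ differ by at most $P$. They must be equal, since otherwise (3.1) would contradict $A_N(z)\ge3L/4$. Therefore $ap$ is a multiple of $q$ for some $1\le a\le3\Lambda$.

The concatenation $\Gamma$ of $\beta,f^p(\beta),\dots,f^{(a-1)p}(\beta)$ joins $y$ to $y_{ap}\in W$. Its image $f^m(\Gamma)$ starts at $y_m\in W$. By (3.4) and (3.5), this image lies in $B_{2N}(z,(3\Lambda+1)\varepsilon L)\subset U$. Hence $\Gamma\subset W$, and $y\in W$. $\square$

## 4. Pullbacks near a non-repetitive point

Call $E=D_{3N}(x,\varrho)$ an *$N$-admissible disk* if
$$x\in J,\qquad0<\varrho\le M,\qquad A_N(x)\ge L+12\varrho.$$
Put $\nu(N,s)=\min\{3N,\lfloor s/2\rfloor\}$.

**Proposition 4.1.** *If $N\ge N_0$ and $E_0,\dots,E_n$ is a pullback of an $N$-admissible disk, then $E_n$ has $d_{\nu(N,n)}$-diameter at most $2M$.*

We argue by induction on $n$, for all $N$ simultaneously. The inductive step is the following lemma.

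**Lemma 4.2.** *Let $E_0,\dots,E_n$ be a pullback of an $N$-admissible disk, and suppose that Proposition 4.1 holds for all shorter pullbacks. Then there are $0\le u\le v\le n$ with the following properties.*

*(a) $E_s$ has $d_{\nu(N,s)}$-diameter at most $2M$ for $s\le\min\{n,v+6N\}$.*

*(b) Either $v=n$, or $v>0$ and $E_v$ lies in an $N'$-admissible disk with $N'\ge2N$.*

*(c) At most $(2d-2)(k+1)$ of the sets $E_0,\dots,E_u$ contain a critical point.*

*(d) If $u<v$, there is $1\le q\le N$ such that, for $u+q\le s\le v-q$, the set $E_s\cup f^q(E_s)$ lies in a $d_N$-ball of radius $L$ centered on $J$.*

*Proof.* Write $E_0=D_{3N}(x,\varrho)$. Choose a backward orbit $x_{-s}\in E_s$ of $x$, and let $V_s\supset E_s$ be the pullback of $V_0=D_{3N}(x,2\varrho)$.

**Step 1. A direct estimate.** If $V_s$ meets $V_{s+q}$ with $1\le q\le P$, then $V_0$ contains a point and its $q$-th image. This gives $A_N(x)\le4M$, which is false for large $L$. So adding $7\Lambda N$ terms to the sequence $(V_s)$ raises its multiplicity by at most $7\Lambda K+1$.

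By Lemma 2.3 and the choice of $M$, if $V_0,\dots,V_a$ has multiplicity at most $k+1$, then
$$E_s\subset D_{\lfloor s/2\rfloor}(x_{-s},M)\qquad(s\le a+7\Lambda N).\tag{4.1}$$
This estimate uses only $x\in J$, $\varrho\le M$ and $A_N(x)\ge L/2$. It always applies with $a=0$.

If $V_0,\dots,V_{n-1}$ has multiplicity at most $k$, take $u=v=n$, and we are done. Otherwise let $a<n$ be the first index for which $V_0,\dots,V_a$ has multiplicity $k+1$.

**Step 2. The size of $V_s$.** We claim that for $s\le a$ the $d_{\nu(N,s)}$-diameter of $V_s$ is at most a constant $r$ independent of $L$ and $N$.

Suppose this holds for all smaller indices. Then the earlier domains have diameter less than $\delta/8$. This follows from the choice of $n_1$ for indices at least $2n_1$. For smaller indices it follows from Lemma 2.1(1), since $N_0$ is large. So each earlier domain contains at most one critical value. Hence $V_s$ is simply connected, and $f^s:V_s\to V_0$ has degree at most $D=d^{(2d-2)(k+1)}$.

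Let $G=G_{3N}(x)$ and $\theta=1/(40M)$. Choose points $w\in V_0$, their number bounded in terms of $M$, such that the disks $D_G(w,\theta\varrho)$ cover $V_0$. Let $\alpha\subset V_0$ be a geodesic of $G$ which starts at one such $w$ and has length less than $\theta\varrho$. We bound the lifts of $\alpha$ by $f^s$ in two cases.

First suppose that $D_G(w,2\theta\varrho)$ contains a point $w'\in J$. Apply (2.2) to the Riemann map of $G$ centered at $w'$. We obtain
$$\alpha\subset D_G(w',3\theta\varrho)\subset D_{3N}(w',\varrho/2).$$
By (3.1), $A_N(w')\ge L+6\varrho$, so the last disk is $N$-admissible. Since $s<n$, each lift of $\alpha$ has $d_{\nu(N,s)}$-diameter at most $2M$.

Next suppose that $D_G(w,2\theta\varrho)$ lies in the Fatou set. All its points satisfy $A_N\ge L$. We check that it contains no postcritical point.

By Sullivan's theorem, all but finitely many postcritical points in the Fatou set lie in periodic components. The finitely many exceptions are at a positive distance from $J$, so they miss our disk when $N_0$ is large. Let $p$ be a common period of the periodic components. For the other postcritical points $y$, the hyperbolic distance from $y$ to $y_p$ is bounded, by the Schwarz–Pick lemma. By (2.1), $A_N(y)<L$ when $L$ and $N_0$ are large.

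Thus all pullbacks of our disk are univalent. By (2.1), the lifts of $\alpha$ have length bounded by a constant depending only on $f$, in every metric $\sigma_m$.

Each point of $V_s$ is joined by a lift of some $\alpha$ to a preimage in $V_s$ of some $w$. Each $w$ has at most $D$ such preimages, and $V_s$ is connected. The claim follows. We take $L$ so large that $r+2M\le\varepsilon L$.

**Step 3. Many clear times.** There are indices $a_0<\dots<a_k\le a$ such that the $V_{a_i}$ have a common point. Put $\Delta=a_k-a_0$. By Step 1, $\Delta>kP$.

Pushing forward, we see that $V_{a_j-a_i}$ meets $V_0$ whenever $i<j$. For every $i$, one of $a_i-a_0$ and $a_k-a_i$ is at least $\Delta/2$. So there are at least $k/2$ indices $s\in[\Delta/2,\Delta]$ with $V_s\cap V_0\ne\emptyset$. By Step 2, these satisfy
$$d_{3N}(x_{-s},x)\le\varepsilon L.$$
By (3.1), they also satisfy $A_N(x_{-s})\ge3L/4$, and any two of them are more than $P$ apart.

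Some interval of length $\Delta/24$ contains at least $k/24$ of these indices. Let $u$ be the largest index in it, and put $z=x_{-u}$ and $T=\lfloor\Delta/24\rfloor$. Taking every $6K$-th index in the interval, we find $H$ separated clear times for $z$, all at most $T$.

So Lemma 3.2 applies. Note that $12T\le u\le a$. In particular (c) holds.

**Step 4. The two cases.** In case (i) of Lemma 3.2, take $v=u$. Since $u\ge6N'$, (4.1) gives $E_u\subset D_{3N'}(z,M)$. This disk is $N'$-admissible, so (b) holds. Property (a) follows from (4.1).

In case (ii), let $v$ be the first index $u+jq\le n$ with $j\ge1$ and $A_{\Lambda N}(x_{-u-jq})\ge2L$. If there is no such index, put $v=n$. By Lemma 3.3,
$$d_{2N}(x_{-u-jq},z)\le\varepsilon L\qquad(j\ge0,\ u+jq<v).\tag{4.2}$$

We claim that
$$E_s\subset D_{3\Lambda N}(x_{-s},M)\qquad(u\le s\le\min\{n,v+6N\}).\tag{4.3}$$
For $s\le u+7\Lambda N$, this follows from (4.1), since $u\ge6\Lambda N$. For larger $s$, choose $s'=u+jq<v$ with $6\Lambda N\le s-s'\le7\Lambda N$. By induction, $E_{s'}\subset D_{3N}(x_{-s'},M)$. By (4.2) and (3.1), $A_N(x_{-s'})\ge L/2$. Applying (4.1) to this disk, with $a=0$, proves (4.3).

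Properties (a) and (b) now follow from (4.1) and (4.3), with $N'=\Lambda N$. For $u+q\le s\le v-q$, pushing (4.2) forward by fewer than $q$ steps gives $d_N(x_{-s},x_{-s+q})\le2\varepsilon L$. Together with (4.3), this proves (d). $\square$

*Proof of Proposition 4.1.* Apply Lemma 4.2. If $n\le v+6N$, use (a). Otherwise apply the induction hypothesis to the $N'$-admissible disk in (b). The remaining pullback has length $n-v<n$, and $\nu(N',n-v)\ge3N$. $\square$

*Proof of Theorems 1.1 and 1.2.* Let $x\in J$ be non-repetitive. There are $\eta>0$ and arbitrarily large $N_*$ such that
$$\max_{t\le N_*}\operatorname{dist}(x_t,x_{t+q})>\eta\quad\text{for all }1\le q\le\eta N_*.\tag{4.4}$$
Take $K\ge2/\eta$ in §3. Choose such an $N_*\ge N_0$ so large that $\operatorname{diam}B_{N_*}(y,2L)<\eta$ for all $y\in J$, and put $N=2N_*$.

If $d_N(x,x_q)<2L$, then $\operatorname{dist}(x_t,x_{t+q})<\eta$ for all $t\le N_*$. So (4.4) gives $A_N(x)\ge2L$.

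Call a critical point $c$ *cyclic* if there is $q\ge1$ with $\operatorname{dist}(c_t,c_{t+q})\le\eta$ for all $t\ge0$. Every point in the closure of its orbit has the same property, whereas $x$ does not, by (4.4). So we can choose an $N$-admissible disk $E=D_{3N}(x,\varrho)$ which misses all cyclic critical orbits.

Pullbacks of $E$ then contain only non-cyclic critical points. For each $q$ there is $t(q)$ such that every non-cyclic critical point $c$ satisfies $\operatorname{dist}(c_t,c_{t+q})>\eta$ for some $t\le t(q)$.

Let $\eta'>0$. Choose $N^*\ge N$ with $\operatorname{diam}B_{3N^*}(y,3M)<\eta'$ for all $y\in J$. Given a pullback $E_0,\dots,E_n$ of $E$, apply Lemma 4.2 repeatedly, each time restarting from the admissible disk in (b). The scale at least doubles at each restart.

If we reach a scale at least $N^*$ with at least $6N^*$ steps remaining, then $\operatorname{diam}E_n<\eta'$ by Proposition 4.1.

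Otherwise, all but at most $6N^*$ steps are covered by at most $\log_2N^*$ applications of Lemma 4.2, each at a scale less than $N^*$. In each application, (d) shows that the pullback of $E$ contains no critical point at indices $s$ with $u+q+t(q)\le s\le v-q$. Together with (c), this bounds the number of $E_s$ containing a critical point in terms of $N^*$.

By Proposition 4.1, all the $E_s$ have diameter less than $\delta/8$, as in Step 2. Thus $E_n$ is simply connected, its Riemann map is an $n$-disk, and the degree of $f^n:E_n\to E$ is bounded in terms of $N^*$. By (F2), each component of $f^{-n}(D_{3N}(x,\varrho/2))$ in $E_n$ has $d_n$-diameter bounded in terms of $N^*$. It also meets $J$. By Lemma 2.1(1), its diameter is less than $\eta'$ once $n$ is large.

Hence $x$ is a shrinking point. This proves Theorem 1.2, and with it Theorem 1.1. $\square$

*Proof of Corollary 1.3.* The closed set $Z(f)$ contains no strictly preperiodic point, and such points are dense in $J$. Every neighborhood of a boundary point of a rotation domain contains a disk inside that domain. The pullbacks of this disk along the cycle of rotation domains do not shrink. So the boundary lies in $Z(f)$. $\square$

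## 5. Local connectivity of the Julia sets

**Lemma 5.1.** *If $f$ has no parabolic cycle and $Z(f)$ contains no critical point, then $Z(f)=\emptyset$.*

*Proof.* Suppose $x\in Z=Z(f)$. Choose $\delta_1>0$ such that all critical points are more than $3\delta_1$ away from $Z$. Let
$$Y=\{y\in J:\operatorname{dist}(y,Z)\ge\delta_1/2\}.$$
Let $C$ be an absolute constant such that the double of any small disk is covered by $C$ disks of a quarter of its radius, centered in that double.

We choose three further constants, in order.

- Choose $\delta_2$ so that the preimage components of a connected set of diameter at most $C\delta_2$ have diameter at most $\delta_1$.
- Choose $\delta_3<\delta_1/4$ so that the pullbacks of the disks $B(y,\delta_3)$, $y\in Y$, shrink uniformly and all have diameter at most $\delta_2$. This is possible because $Y$ is a compact set of shrinking points.
- Choose $\delta_4\le\delta_2$ so that the preimage components of a connected set of diameter at most $\delta_4$ have diameter at most $\delta_3/4$.

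Since there are no parabolic cycles, the forward orbit of a compact subset of the Fatou set is relatively compact in the Fatou set. Hence all iterated preimages of a sufficiently small disk $B$ centered at $x$ lie as close to $J$ as we wish. We require them to lie within $\delta_3/4$ of $J$, and we require $B\subset B(x,\delta_1)$. By Koebe's theorem and (F1), we may also require the following: if $2B'\subset B$ and a pullback of $2B'$ is univalent, then the corresponding pullback of $B'$ has diameter at most $\delta_4$.

We claim that whenever $4B'\subset B$, every pullback $B'_0,\dots,B'_n$ of $B'$ has $\operatorname{diam}B'_n\le\delta_2$. Assume this for shorter pullbacks. Let $s_0$ be the first index for which $B'_{s_0}$ is not contained in the $\delta_1$-neighborhood of $Z$, with $s_0=n+1$ if there is none.

The pullback of $2B'$ is univalent at every index $s<s_0$. Indeed, suppose it is univalent at $s-1$. Covering $2B'$ by $C$ smaller disks and using the induction hypothesis, we see that its diameter at $s-1$ is at most $C\delta_2$. So its diameter at $s$ is at most $\delta_1$, and it contains no critical point.

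Thus $\operatorname{diam}B'_s\le\delta_4$ for $s<s_0$. If $s_0\le n$, then $B'_{s_0}\subset B(y,\delta_3)$ for some $y\in Y$. The claim follows.

Now let $B'$ be centered at $x$. Univalent pullbacks of $2B'$ make $B'$ shrink uniformly, by Koebe's theorem and (F1). If $n-s_0$ is large, then $B'_n$ is small by the choice of $\delta_3$. If $n-s_0$ is bounded and $n$ is large, then $B'_{s_0-1}$ is small, and so is $B'_n$. Therefore $x$ is a shrinking point, a contradiction. $\square$

*Proof of Theorem 1.4.* The set $Z(f)$ is closed and forward invariant. By Theorem 1.2 and the hypothesis, it contains no critical point. So $Z(f)=\emptyset$ by Lemma 5.1. Choose $r>0$ such that the pullbacks of the disks $B(y,r)$, $y\in J$, shrink uniformly.

Suppose that $J$ is connected and is not the sphere. Every periodic Fatou component is then a simply connected attracting basin. By Whyburn's criterion [Mi, §19], it suffices to prove that the Fatou components have locally connected boundaries and diameters tending to zero.

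Let $U$ be a periodic component. Passing to an iterate, we may assume it is fixed. In a Riemann coordinate, $f|_U$ is a Blaschke product which is topologically conjugate to $z\mapsto z^e$, $e\ge2$, near the unit circle. So a collar of $U$ is divided into the usual Carleson boxes $Q_I$, indexed by $e$-adic arcs. Each $Q_I$ is the union of the Whitney boxes $W_{I'}$ with $I'\subset I$. The map $f$ sends each box homeomorphically to a box of the previous generation. Hence the diameters of the Whitney boxes tend to zero.

Choose $m$ so that pullbacks of length $m$ of the disks $B(y,r)$ have diameter less than $r/8$. Then choose $j$ so that Whitney boxes of generation at least $j$ have diameter less than $r/(8m+8)$ and lie within $r/4$ of $J$.

We claim that a Carleson box of generation $j$, truncated at any depth $i$, has diameter at most $r/2$. This is clear for $i\le m$. For $i>m$, the box consists of its first $m$ generations together with truncated boxes of generation $j+m$. By induction, $f^m$ maps each of the latter into some $B(y,r)$, so each has diameter less than $r/8$. The total diameter is at most $2(r/8+r/8)$, as claimed.

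Thus every Carleson box of generation $j$ lies in some $B(y,r)$, and the diameters of deeper Carleson boxes tend to zero. The Riemann map extends continuously, so $\partial U$ is locally connected. The boundaries of the preimage components are then locally connected too.

Finally, each Fatou component $U'$ first reaches a periodic component $U$ with uniformly bounded degree. Cover $U$ by one closed hyperbolic disk and finitely many Carleson boxes, each lying in some $B(y,r)$. Their preimages cut $U'$ into a bounded number of connected sets. The preimages of the boxes shrink with the generation of $U'$. By (F2) and Koebe's theorem, the preimage components of the hyperbolic disk have diameter at most a constant times the inradius of $U'$. These inradii tend to zero because the Fatou components are disjoint. The proof is complete. $\square$

**Remark 5.2.** Suppose that the orbit closure of a critical point $c\in J$ contains a repelling cycle. If $c$ lands on the cycle, then $c$ is non-recurrent. Otherwise, consider the times at which the orbit is closer to the cycle than ever before, in a metric expanded near the cycle. At the preceding times the orbit accumulates on a preimage of the cycle which is not in the cycle, and this point is non-recurrent. In both cases $c$ satisfies the hypothesis of Theorem 1.4.

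## 6. Proof of Lemma 2.2

*Proof.* The inclusion $V_0\subset G:=G_n(a)$ is clear. We first show that $V_0$ has bounded area in the hyperbolic metric of $G$.

Fix a finite set $Y$ which contains the critical values and has at least three points. Put
$$X=\bigcup_{j=0}^{2n}f^j(Y),\qquad\Omega=\overline{\mathbb C}\setminus X.$$
By the Gauss–Bonnet formula, $\Omega$ has hyperbolic area at most $2\pi(2n+1)\#Y$. The domains $V_n,\dots,V_{2n}$ have multiplicity at most $k$. So for some $t\in[n,2n]$,
$$\int_{V_t\cap\Omega}\rho_\Omega^2\le4\pi k\,\#Y.\tag{6.1}$$

If $V_{s+1}$ contains no critical value, then $f$ is injective on $V_s$, because $V_{s+1}$ is simply connected. At most $(2d-2)k$ of the domains contain a critical value. Hence $f^t$ is at most $d^{(2d-2)k}$-to-one on $V_0$.

Let $z\in V_0$ with $z_t\in\Omega$, and let $\pi:\mathbb D\to\Omega$ be a universal covering with $\pi(0)=z_t$. The critical values of $f^t$ lie in $X$. So there is a holomorphic map $\varphi$ on $\mathbb D$ with $\varphi(0)=z$ and $f^t\circ\varphi=\pi$.

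For $s\le t$, the map $f^s\circ\varphi$ omits $Y$, since $f^{t-s}(Y)\subset X$. By Montel's theorem there is $c>0$, depending only on $Y$ and $\delta$, such that
$$f^s(\varphi(c\mathbb D))\subset B(z_s,\delta/4)\qquad(0\le s\le t).$$
Since $\operatorname{dist}(z_s,a_s)\le\delta/8$ and $t\ge n$, we get $\varphi(c\mathbb D)\subset G$. The Schwarz lemma gives
$$\rho_G\le c^{-1}(f^t)^*\rho_\Omega$$
on $V_0$, outside a finite set. Combining this with (6.1) and the bound on the valence,
$$\int_{V_0}\rho_G^2\le C,\tag{6.2}$$
where $C$ depends only on $f$ and $k$.

Let $h=\rho_G/\rho_{V_0}$. In Riemann coordinates centered at a point of $V_0$, the inclusion $V_0\subset G$ is a univalent self-map of $\mathbb D$ fixing $0$. By Koebe's distortion theorem and the Schwarz lemma, $h$ varies by at most an absolute factor on each hyperbolic disk of radius $1$ in $V_0$.

Let $R=\operatorname{dist}_{V_0}(a,b)$. On the $V_0$-geodesic from $a$ to $b$, choose points $w_1,\dots,w_p$ at consecutive distance $2$, with $p\le1+R$, such that every point of the geodesic is within distance $2$ of one of them. The unit disks about the $w_i$ are disjoint. So (6.2) gives $\sum_i h(w_i)^2\le C'$. By the Cauchy–Schwarz inequality,
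$$\operatorname{dist}_G(a,b)\le C''\sum_{i=1}^p h(w_i)\le C_k\sqrt{1+R}.$$
This ends the proof of Lemma 2.2. $\square$
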